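\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\CC{\mathbb C}\def\FF{\mathbb F}\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}
\def\cO{\mathcal O}\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cU{\mathcal U}
\def\cA{\mathcal A}\def\cS{\mathcal S}
\def\fg{\mathfrak g}\def\fa{\mathfrak a}\def\fk{\mathfrak k}\def\fp{\mathfrak p}\def\fm{\mathfrak m}
\def\Xbar{\overline X}\def\Kt{\widetilde K}\def\phibar{\overline\varphi}
\def\Fr{\mathrm{Fr}}
\def\Gal{\operatorname{Gal}}\def\Aut{\operatorname{Aut}}\def\End{\operatorname{End}}
\def\Lie{\operatorname{Lie}}\def\Ad{\operatorname{Ad}}\def\ad{\operatorname{ad}}
\def\vol{\operatorname{vol}}

\title{A converse to the congruence relation}
\author{Claude}
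\date{Autonomous unpublished manuscript}
\thanks{MSC(2020): 11G18, 14G35, 14K10, 32M15}

\begin{document}

\begin{abstract}
The Eichler--Shimura congruence relation places the graph of Frobenius inside the reduction of a finite \'etale correspondence. We show that a smooth projective variety with this property at a single prime is, up to a finite \'etale cover, a Kuga family of abelian varieties over an arithmetic quotient of a bounded symmetric domain. If the property holds at a set of primes of density one, the family is of Hodge type. Nothing is assumed about the dimension, the canonical class or the fundamental group. The general case uses the recently announced proof of Campana's abelianity conjecture. That input is not needed for varieties of general type, for linear fundamental groups, or in dimension at most three.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

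Let $k$ be a finite extension of $\QQ_p$, with ring of integers $\cO$ and residue field $\FF_q$. Let $C$ be its completed algebraic closure, with residue field $\FF$, and fix an isomorphism of fields $C\cong\CC$. Let $X$ be a smooth, projective, geometrically connected variety over $k$. By a \emph{model} of $X$ we mean a smooth separated $\cO$-scheme $\cX$ of finite type with generic fiber $X$, whose geometric special fiber $\Xbar$ is irreducible. It need not be proper. We write $\Fr_q\subset\Xbar\times\Xbar$ for the graph of the Frobenius morphism.

An \emph{\'etale correspondence} on $X$ is a variety $T$ over $C$ with two finite \'etale maps $p_1,p_2:T\to X_C$. Its \emph{reduction} is the special fiber of the closure of its image in $(\cX\times\cX)_{\cO_C}$. Denote the specialization of cycles by $\sigma$, and consider two conditions on $\cX$:
\begin{itemize}
\item[(CR)] There are $r\geq1$ and $\QQ$-linear combinations $A_0,\dots,A_{r-1}$ of \'etale correspondences for which the cycle $\Fr_q^r+\sum_{i<r}\Fr_q^i.\sigma(A_i)$ is zero.
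\item[(FL)] For some $m\geq 1$, the graph $\Fr_{q^m}$ lies in the reduction of an \'etale correspondence.
\end{itemize}
The first is the shape of the congruence relation on a Shimura variety, in its correspondence theoretic form. There the $A_i$ are the coefficients of the Hecke polynomial. The second, ``Frobenius lifts'', follows from the first (lemma \ref{crfl}).

The congruence relation is due to Eichler and Shimura for modular curves, and was conjectured in general by Blasius and Rogawski \cite{BR}. It was proved for Siegel varieties in \cite[chapter VII]{FC}. B\"ultel \cite{Bu} proved it for inner forms of split groups of Hodge type under a hypothesis on vertical components, using Noot's $CM$-lifts \cite{No}. For the later development see Lee \cite{Le} and Wu \cite{Wu}; the cohomological form is now available for varieties of abelian type \cite{DHKZ}.

This paper asks which varieties satisfy a congruence relation at all. If there were others, the method of Eichler and Shimura might give access to their zeta functions as well. The question concerns cycles, since on cohomology Frobenius always satisfies its characteristic polynomial. For curves it belongs to Ihara's axiomatic study of congruence relations \cite{Ih}. In genus at least two it is answered by Margulis' commensurator criterion \cite{Ma}, as applied to correspondences by Mochizuki \cite{Mc}; see also \cite{Kr}. In higher dimension, the results known to us assume more structure from the start. Moonen \cite{Mo} recognizes Shimura varieties by their Serre--Tate coordinates, among the subvarieties of Siegel space. Nadel \cite{Na} and Frankel \cite{Fr} treat complex manifolds with ample canonical bundle whose universal cover has many automorphisms. We answer the question for all smooth projective varieties.

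Let $D$ be a bounded symmetric domain, and let $S=\Gamma\backslash D$ be a compact quotient by a torsion free arithmetic group. A polarized abelian scheme $A\to S$ has a period map $z\mapsto J_z$, from $D$ to the Siegel space of a symplectic $\QQ$-vector space $V$. Following Kuga and Satake \cite[chapter IV]{Sa}, we call $A$ a \emph{Kuga variety} if there is a homomorphism of Lie algebras $r:\Lie\Aut(D)\to\mathfrak{sp}(V_\RR)$ with
\begin{equation}\label{kuga}
J_{\exp(\xi)z}=e^{r(\xi)}J_ze^{-r(\xi)}.
\end{equation}
We allow $A=S$, and we allow $S$ to be a point. We say that $A$ is \emph{of Hodge type} if the image of $S$ in the Siegel modular variety is a special subvariety.

\begin{thm}\label{main}
If some model of $X$ satisfies $(FL)$, then $X_\CC$ has a finite \'etale cover which is a Kuga variety. In particular, if $X$ is of general type, then $X_\CC$ is an arithmetic quotient of a bounded symmetric domain.
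\end{thm}

\begin{thm}\label{many}
Let $X$ be a smooth, projective, geometrically connected variety over a number field $k\subset\CC$. Suppose that a smooth projective model over $\cO_k[1/n]$ satisfies $(FL)$ at a set of primes of density one. Then $X_\CC$ has a finite \'etale cover which is a Kuga variety of Hodge type.
\end{thm}

One ingredient is at present a preprint, namely the proof \cite{OA} of Campana's abelianity conjecture. It enters only in lemma \ref{structure}. It is not needed if $X$ is of general type, if $\dim X\leq3$, or if $\pi_1(X_\CC)$ is linear. We do not treat open varieties.

The proof has three parts. A correspondence gives an automorphism $\varphi$ of the function field of the universal pro-\'etale cover of $X$. In section \ref{gauss} we show that under $(FL)$ every $\varphi$-stable subfield has a perfect residue field at the Gauss valuation. Hence no $\varphi$-stable extension is both finitely generated and transcendental. This is the only use of characteristic $p$ in theorem \ref{main}. It forces the fundamental group to be generically large. By results of Koll\'ar and Campana, a cover of $X$ is then birational to an abelian scheme over a base of general type.

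In section \ref{gentype} we identify the base. Here we follow the strategy of Nadel and Frankel, but the canonical bundle is only big, so their theorems do not apply directly.

In section \ref{abelian} the property of $\varphi$ is used once more, to show that no proper subvariety of the abelian scheme is invariant. This turns the birational map into an isomorphism. Theorem \ref{many} is proved in section \ref{hodge}, and section \ref{examples} discusses examples.

\section{Operations on Correspondences}

In this section varieties are smooth, projective and connected over $C\cong\CC$, and automorphisms of fields are $C$-linear.

\subsection{The universal pro-\'etale cover}\label{tower}
For a variety $Y$ let $\Kt_Y$ be the union of the function fields of its connected finite \'etale covers, inside an algebraic closure of $C(Y)$. It is unchanged if $Y$ is replaced by a birational variety or by a finite \'etale cover. Let $\widetilde Y$ be the normalization of $Y$ in $\Kt_Y$.

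Let $T$ be a connected \'etale correspondence on $Y$, and embed $C(T)$ in $\Kt_Y$ by means of $p_1$. Since $p_2$ is finite \'etale too, $p_2^*:C(Y)\to\Kt_Y$ extends to an automorphism $\varphi$ of $\Kt_Y$. It comes from an automorphism of $\widetilde Y$. We are free to replace $\varphi$ by $\varphi\tau$ with $\tau\in\Gal(\Kt_Y/C(Y))$.

Conversely let $\varphi$ be any automorphism of $\Kt_Y$. The field $C(Y)\cdot\varphi C(Y)$ and its image under $\varphi^{-1}$ belong to finite \'etale covers $Y_1$ and $Y_2$ of $Y$, and $\varphi$ defines a birational map between these. We call $\varphi$ \emph{regular} on $Y$ if this map is an isomorphism. Then $\varphi$ comes from an \'etale correspondence. Regularity is automatic if $Y$ contains no rational curves, because a rational map from a smooth variety to a projective variety without rational curves is a morphism.

\subsection{Commensurating groups}\label{comm}
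Let $\cY$ be the topological universal cover of $Y$, with deck group $\Gamma$. We identify $\Kt_Y$ with the field of meromorphic functions on $\cY$ that are invariant under a subgroup of finite index in $\Gamma$. If $\varphi$ is regular, the isomorphism $Y_1\cong Y_2$ lifts to an automorphism $g$ of $\cY$ which commensurates $\Gamma$, and
\begin{equation}\label{gtau}
\varphi=g^*\circ\tau\quad\text{with }\tau\in\Gal(\Kt_Y/C(Y)).
\end{equation}
Let $\Lambda(Y,\varphi)\subset\Aut(\cY)$ be the group generated by $\Gamma$ and $g$. It commensurates $\Gamma$.

\begin{lem}\label{nofunctions}
Suppose that $\varphi$ is regular and fixes no element of $\Kt_Y\setminus C$. Then a meromorphic function on $\cY$ which is invariant under a subgroup of finite index in $\Lambda(Y,\varphi)$ is constant.
\end{lem}
\begin{proof}
The elementary symmetric functions of its translates lie in $C(Y)$ and are fixed by $g^*$. By \eqref{gtau} they are fixed by $\varphi$, so they are constant.
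\end{proof}

\section{A Proposition on the Gauss Valuation}\label{gauss}

We return to the notation of the introduction, and put $K=C(X)$ and $\Kt=\Kt_{X_C}$.

\begin{lem}\label{crfl}
$(CR)$ implies $(FL)$.
\end{lem}
\begin{proof}
The irreducible cycle $\Fr_q^r$ must occur in $\Fr_q^i.Z$, for some $i<r$ and some component $Z$ of $\sigma(A_i)$. The support of $\Fr_q^i.Z$ consists of the pairs $(x,y)$ with $(x^{q^i},y)\in Z$. So $Z$ contains $\Fr_{q^{r-i}}$.
\end{proof}

From now on assume $(FL)$. After an unramified extension of $k$ we have $m=1$. The local ring of $\cX_{\cO_C}$ at the generic point of $\Xbar$ is a valuation ring of $K$, with residue field $\FF(\Xbar)$. We call its valuation the Gauss valuation. Let $\kappa_0$ be the function field of $\cX_{\FF_q}$.

\begin{lem}\label{frobenius}
There are an extension $w$ of the Gauss valuation to $\Kt$ and an automorphism $\varphi$ of $\Kt$, regular on $X_C$, with the following properties.
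\begin{itemize}
\item[(i)] $\varphi$ preserves $w$, and the residue field $\kappa$ of $w$ is perfect.
\item[(ii)] The induced automorphism of $\kappa$ has the form $\phibar(a)=\theta(a)^q$ with $\theta\in\Aut(\kappa/\kappa_0)$.
\end{itemize}
In particular, every $a\in\kappa$ satisfies $\phibar^n(a)=a^{q^n}$ for some $n\geq1$.
\end{lem}
\begin{proof}
Choose a connected \'etale correspondence $T$ whose reduction contains $\Fr_q$. Choose a valuation ring of $C(T)$ which dominates the local ring, at the generic point of $\Fr_q$, of the closure of the image of $T$. Since $\Fr_q$ dominates both factors $\Xbar$, this valuation restricts to the Gauss valuation under both $p_1^*$ and $p_2^*$. Extend it to a valuation $w$ of $\Kt$, and extend $p_2^*$ to $\varphi$ as in \ref{tower}.

The valuations $w$ and $w\circ\varphi$ agree on $K$, so they are conjugate under $\Gal(\Kt/K)$. After replacing $\varphi$ by a suitable $\varphi\tau$ they are equal. The equations of $\Fr_q$ give $\phibar(a)=a^q$ for $a\in\kappa_0$. For such $a$ and all $n$ it follows that $a=(\phibar^{-n}a)^{q^n}$. So $\kappa$ contains the perfect closure of $\kappa_0$. Being algebraic over it, $\kappa$ is perfect.

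Now $\theta(a)=\phibar(a)^{1/q}$ defines an automorphism of $\kappa$ over $\kappa_0$. Its orbits are finite because $\kappa/\kappa_0$ is algebraic. This gives the last assertion.
\end{proof}

We call a subfield $L$ \emph{stable} if it contains $C$ and $\varphi(L)=L$.

\begin{defn}
An automorphism $\varphi$ of an extension field of $C$ is called expanding if every finitely generated extension $L'/L$ of stable subfields is finite.
\end{defn}

An expanding automorphism fixes no element $u\notin C$, as one sees from the extension $C(u)/C$. Its restriction to a stable subfield is again expanding.

\begin{prop}\label{expanding}
The automorphism of lemma \ref{frobenius} is expanding.
\end{prop}
\begin{proof}
Write $\kappa(L)$ for the residue field of a subfield $L$. If $L$ is stable, then $\kappa(L)$ is perfect. Indeed, any $a\in\kappa(L)$ equals $(\phibar^{-n}a)^{q^n}$ for some $n\geq1$, and $\phibar^{-n}a\in\kappa(L)$.

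Let $L'/L$ be a finitely generated extension of stable subfields, of transcendence degree $e$. In each step of $C\subset L\subset L'\subset\Kt$ the transcendence degree of the residue fields is at most that of the fields. For $\Kt/C$ both are equal to $\dim X$. So they are equal in each step.

Choose $t_1,\dots,t_e\in L'$ whose residues form a transcendence basis of $\kappa(L')$ over $\kappa(L)$. They are algebraically independent over $L$, and $L(t_1,\dots,t_e)$ has residue field $\kappa(L)(\bar t_1,\dots,\bar t_e)$. As $L'$ is finite over $L(t_1,\dots,t_e)$, the field $\kappa(L')$ is finite over this rational function field. Such a field is imperfect unless $e=0$.
\end{proof}

\begin{rem}
For the Siegel variety, the perfectness of $\kappa$ is the phenomenon behind Scholze's anticanonical tower \cite[chapter III]{Sc}. Here we use it to restrict the geometry of $X$.
\end{rem}

\section{A Proposition on Varieties of General Type}\label{gentype}

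\begin{prop}\label{symmetric}
Let $Y$ be a smooth projective complex variety of general type, of dimension $n\geq1$. Let $\varphi$ be an automorphism of $\Kt_Y$ which fixes no nonconstant function. Then the canonical model of $Y$ is a smooth arithmetic quotient $S=\Gamma\backslash D$ of a bounded symmetric domain, and the closure of $\Lambda(S,\varphi)$ in $\Aut(D)$ contains $\Aut(D)^\circ$.
\end{prop}

The proof occupies this section. As in \cite{Na} and \cite{Fr}, we first show that a certain automorphism group is semisimple, and then use a harmonic map.

\subsection{A Lie group}
Let $Z$ be the canonical model \cite{BCHM}. We replace $Y$ by the functorial resolution of $Z$, whose formation commutes with \'etale maps. By \cite{Ta} we have $\pi_1(Y)=\pi_1(Z)$. So each finite \'etale cover of $Y$ is the functorial resolution of an \'etale cover of $Z$, and the latter is its canonical model. A birational map between two covers of $Y$ induces an isomorphism of canonical models, hence of their resolutions. Therefore $\varphi$ is regular on $Y$. Let $\cY$, $\Gamma$ and $\Lambda=\Lambda(Y,\varphi)$ be as in \ref{comm}.

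By \cite[theorem 7.8]{EGZ}, $Z$ has a unique singular K\"ahler--Einstein metric with bounded potentials and $\mathrm{Ric}(\omega)=-\omega$. It is smooth and of finite volume on $Z_{reg}$. Let $\cU\subset\cY$ be the preimage of $Z_{reg}$, a connected dense open set. By uniqueness on the finite covers of $Z$, the group $\Lambda$ acts on $(\cU,\omega)$ by isometries.

The isometry group of a connected Riemannian manifold, complete or not, is a Lie group which acts properly. Let $G$ be the closure of $\Lambda$ in it. Then $G$ acts holomorphically on $\cU$, and $\Gamma$ is discrete in $G$.

\begin{lem}\label{lattice}
$\Gamma$ is a lattice in $G$. Hence $\Gamma\cap G^\circ$ is a lattice in $G^\circ$, and $\Gamma G^\circ$ has finite index in $G$.
\end{lem}
\begin{proof}
Let $\mu$ be a left Haar measure, and $\Omega$ a measurable fundamental domain for $\Gamma\backslash G$. Let $B\subset\cU$ be compact of positive volume. The set $P=\{h\in G:hB\cap B\neq\emptyset\}$ is compact. For each $y\in\cU$, the set $\{h:y\in hB\}$ lies in a left translate of $P$. Unfolding gives
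$$\mu(\Omega)\vol(B)=\int_\Omega\vol(hB)\,d\mu(h)=\int_{\Gamma\backslash\cU}\mu\{h:y\in hB\}\,dy\leq\mu(P)\vol(Z_{reg}).$$
So $\Gamma\backslash G$ has finite measure. Right translations scale this measure by the modular function, which must therefore be trivial. The other assertions hold because $G^\circ$ is open and normal.
\end{proof}

By lemmas \ref{nofunctions} and \ref{lattice}:
\begin{equation}\label{constant}
\text{a rational function on $Y$ which is $G^\circ$-invariant on $\cU$ is constant.}
\end{equation}
The same is true on every finite \'etale cover of $Y$. In particular $\fg=\Lie G$ is not zero.

The elements of $\fg$ are holomorphic vector fields on $\cU$. The direct image of $T_Y$ on $Z$ is reflexive, since the resolution is functorial \cite[corollary 4.7]{GKK}. So these vector fields extend to $\cY$.

\subsection{Semisimplicity}
\begin{lem}
The Lie algebra $\fg$ is semisimple and has no compact factor.
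\end{lem}
\begin{proof}
A pseudoeffective line bundle $N$ on $Y$ has no nonzero map to $\bigwedge^jT_Y$ for $j\geq1$. Otherwise the big line bundle $N\otimes K_Y$ would map to $\Omega^{n-j}_Y$, whereas a line subsheaf of $\Omega^{n-j}_Y$ has Iitaka dimension at most $n-j$ by Bogomolov's theorem \cite{Bo}.

A nonzero $\Gamma$-stable subspace $\fa\subset\fg$ defines a flat bundle $E$ on $Y$ with fiber $\fa_\CC$. Evaluation is a holomorphic map $E\to T_Y$, of some generic rank $j\geq1$. We derive a contradiction in two cases.

Suppose that the radical of $\fg$ is nonzero. Take for $\fa$ the last nonzero term of its derived series, which is abelian. Since the Einstein constant is not zero, each $\xi\in\fg$ has a Hamiltonian function on $\cU$, namely a fixed multiple of the divergence of $J\xi$. This function is invariant under every $\eta\in\fg$ that commutes with $\xi$. So $\omega(\xi,\eta)=0$ for $\xi,\eta\in\fa$. The values of $\fa$ at $y\in\cU$ thus form an isotropic, hence totally real, subspace of the tangent space. It follows that the kernel of $\fa_\CC\to T_y\cU$ is defined over $\RR$.

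On the connected open set where the rank is $j$, this kernel is a holomorphic map to a Grassmannian with values in the real points. So it is constant. It then consists of vector fields vanishing on an open set, and is zero. Hence the flat line bundle $\det E$ has a nonzero map to $\bigwedge^jT_Y$, which is impossible.

So $\fg$ is semisimple. Suppose that the sum $\fa$ of its compact factors is nonzero. The Killing form makes $E$ unitary flat. The image of $\bigwedge^jE\to\bigwedge^jT_Y$ has rank one. Its double dual is a line bundle which receives a nonzero map from a unitary flat bundle, and so is pseudoeffective. This is again impossible.
\end{proof}

\subsection{The harmonic map}
Let $H=\Aut(\fg)$, and let $D$ be its symmetric space. By \cite[corollary 5.17]{Ra}, $\Ad(\Gamma\cap G^\circ)$ is a lattice in $H^\circ$ and has discrete normalizer. Therefore $\overline\Gamma=\Ad(\Gamma)$ is a lattice in $H$. After passing to a finite \'etale cover of $Y$, and keeping the same $\Lambda$ and $G$, we may assume that $\overline\Gamma$ is torsion free and lies in $H^\circ$. Its subgroups of finite index are Zariski dense, by Borel's theorem.

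By \cite{Co}, any K\"ahler metric on $Y$ gives a unique $\Gamma$-equivariant harmonic map $f:\cY\to D$. The theorem of Siu and Sampson (see \cite{CT}) says two things about it. First, $f$ is pluriharmonic, that is $\nabla^{0,1}\partial f=0$. Second, if $\fg=\fk\oplus\fp$ is the Cartan decomposition at $f(y)$, then
$$W_y=df(T^{1,0}_y\cY)\subset\fp_\CC$$
is an abelian subspace.

For $\lambda\in\Lambda$, the map $\Ad(\lambda)^{-1}\circ f\circ\lambda$ is pluriharmonic, hence harmonic for every K\"ahler metric. It is equivariant under $\Gamma\cap\lambda^{-1}\Gamma\lambda$. By uniqueness on the corresponding cover it equals $f$. So $f|_\cU$ is $G$-equivariant.

By continuity, $df$ carries the vector field of $\xi\in\fg$ to the vector field of $\xi$ on $D$ at every point of $\cY$. Thus $f$ is a submersion. The induced map $Y\to\overline\Gamma\backslash D$ is surjective on fundamental groups, so it is a differentiable fiber bundle with compact connected fibers. Its pullback to $D$ is
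$$Y_D=\ker(\Gamma\to\overline\Gamma)\backslash\cY\longrightarrow D,$$
and the vector fields from $\fg$ descend to $Y_D$.

\begin{lem}
There is an invariant complex structure on $D$ for which $f$ is holomorphic.
\end{lem}
\begin{proof}
We use the following result \cite[\S4]{CT}. For a noncompact simple Lie algebra, an abelian subspace of $\fp_\CC$ has dimension at most $\frac12\dim\fp$. If equality holds and the algebra is not $\mathfrak{sl}_2(\RR)$, then the symmetric space is Hermitian and the subspace is $\fp^+$ or $\fp^-$.

As $f$ is a submersion, $W_y+\overline W_y=\fp_\CC$. The projections of $W_y$ to the simple factors are abelian. Counting dimensions shows that $W_y$ is the sum of these projections, that each has half the dimension, and that $W_y\cap\overline W_y=0$. In a factor $\mathfrak{sl}_2(\RR)$ the projection is a non-real line, and such lines form two discs. So the possible subspaces $W_y\subset\fp_\CC$ form a finite disjoint union of polydiscs.

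Since $W_y\cap\overline W_y=0$, the kernel of $df$ is a complex subspace. So the fibers of $Y_D\to D$ are compact connected complex manifolds. Along a fiber, $f^*TD$ is trivial as a bundle with connection, and pluriharmonicity shows that $y\mapsto W_y$ is holomorphic. It is therefore constant on the fiber. Hence the $W_y$ define an almost complex structure on $D$, for which $f$ is holomorphic. It is $H^\circ$-invariant, because $f|_\cU$ is equivariant and surjective. So $D$ is a bounded symmetric domain.
\end{proof}

We can now finish the proof of proposition \ref{symmetric}. The vector fields from $\fg$ span the tangent bundle of $D$ and lift holomorphically to $Y_D$. Their flows show that the proper map $Y_D\to D$ is a holomorphic fiber bundle. Its fiber $F$ is of general type, since $Y$ is. So $\Aut(F)$ is finite, $Y_D\cong D\times F$, and we obtain a surjective morphism $Y\to F/\Aut(F)$.

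There are no nonzero vector fields on $F$. So those from $\fg$ are tangent to the slices $D\times\{x\}$, and the map to $F/\Aut(F)$ is constant on $G^\circ$-orbits. By \eqref{constant}, $F$ is a point. Thus $f:\cY\to D$ is an isomorphism, and $G^\circ=\Aut(D)^\circ$. The functorial resolution of $Z$ is then a quotient of $D$. Its canonical bundle is ample, so it equals $Z$.

Finally, the commensurator of $\Gamma$ meets $\Aut(D)^\circ$ in a dense subgroup. Margulis' criterion \cite[chapter IX]{Ma}, applied to each irreducible factor, shows that $\Gamma$ is arithmetic.\qed

\section{A Proposition on Abelian Schemes}\label{abelian}

\begin{prop}\label{homogeneous}
Let $S=\Gamma\backslash D$ be a compact quotient of a bounded symmetric domain by a torsion free lattice, possibly a point. Let $A\to S$ be a polarized abelian scheme, and let $\varphi$ be an expanding automorphism of $\Kt_A$. Then $\varphi$ is regular on $A$, and:
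\begin{itemize}
\item[(i)] a closed subset $B\subsetneq A$ whose preimage in $\widetilde A$ is $\varphi$-invariant is empty;
\item[(ii)] $A$ is a Kuga variety.
\end{itemize}
\end{prop}

There are no rational curves on $A$, so $\varphi$ is regular. The universal cover of $A$ is $D\times V_\RR$, with the complex structure $J_z$ on $\{z\}\times V_\RR$. The deck group is $V_\ZZ\rtimes\Gamma$. Let $g$ be as in \eqref{gtau}, and put $\Lambda=\Lambda(A,\varphi)$.

By Liouville's theorem each $\lambda\in\Lambda$ permutes the fibers $\{z\}\times V_\RR$. On a fiber it induces a morphism of abelian varieties, so it is affine with rational linear part. This linear part is continuous in $z$, hence constant. Thus
$$\lambda(z,v)=(\bar\lambda z,\ \rho(\lambda)v+s_\lambda(z)),\qquad \rho(\lambda)J_z\rho(\lambda)^{-1}=J_{\bar\lambda z},$$
where $\bar\lambda\in\Aut(D)$, and $\rho:\Lambda\to GL(V)$ is a homomorphism extending the monodromy of $\Gamma$.

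By \eqref{gtau} the subfield $L=\Kt_S$ is stable. Proposition \ref{symmetric} shows that $\Gamma$ is arithmetic, and that the closure of $\{\bar\lambda:\lambda\in\Lambda\}$ contains $\Aut(D)^\circ$.

\subsection{Invariant subvarieties}
We prove (i). Conjugation by $\lambda$ takes the translation by $v$ to the translation by $\rho(\lambda)v$. So $\Lambda$ contains the translations by
$$M=\sum_{\lambda\in\Lambda}\rho(\lambda)V_\ZZ.$$
The closure of $M/V_\ZZ$ in the torus $V_\RR/V_\ZZ$ has finitely many components. Its identity component is the image of $W_\RR$, for a $\rho(\Lambda)$-stable subspace $W\subset V$.

Let $W'\subset V$ be the smallest subspace containing $W$ for which $W'_\RR$ is stable under all $J_z$. It is $\rho(\Lambda)$-stable too. We claim that $W'=V$.

The image $M''$ of $M$ in $V''=V/W'$ is a $\rho(\Lambda)$-stable lattice. It defines an abelian scheme $A''\to S$, which is a quotient of $A$. The field $L''=L\cdot C(A'')$ consists of the meromorphic functions on $D\times V''_\RR$ that are invariant under $M''\rtimes\Gamma'$, for some $\Gamma'$ of finite index in $\Gamma$. The maps $g^{\pm1}$ act on $D\times V''_\RR$ and normalize $M''$. They also conjugate a subgroup of finite index in $\Gamma$ into any given $V_\ZZ\rtimes\Gamma'$. Hence $g^*L''=L''$.

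The group $\Gal(\Kt_A/C(A))$ preserves $L''$ as well, so $L''$ is stable by \eqref{gtau}. It is finitely generated over $L$. Since $\varphi$ is expanding, $A''$ has relative dimension zero. This proves the claim.

There are countably many subspaces of $V$, and the condition that one of them be $J_z$-stable is analytic in $z$. So for very general $z$, a rational subspace which is stable under $J_z$ is stable under all $J_{z'}$. For such $z$ the claim says that the image of $W_\RR$ is Zariski dense in the abelian variety $A_z$.

The preimage of $B$ in $D\times V_\RR$ is closed and $\Lambda$-invariant, so it is invariant under $W_\RR$. Hence a very general fiber of $A\to S$ is contained in $B$ or disjoint from it. As $B\neq A$, it is disjoint. The image of $B$ in $S$ is therefore a proper closed subset. Its preimage in $D$ is invariant under all $\bar\lambda$, hence under the transitive group $\Aut(D)^\circ$. So it is empty.

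\subsection{The period map}
We prove (ii). Let $R\subset\End(V_\RR)$ be the algebra generated by the $J_z$. Given $h\in\Aut(D)^\circ$, choose $\lambda_i\in\Lambda$ with $\bar\lambda_i\to h$. Conjugation by $\rho(\lambda_i)$ preserves $R$, and these automorphisms converge on the generators. Their limit is an algebra endomorphism $\alpha(h)$ of $R$ with
$$\alpha(h)J_z=J_{hz}.$$
This formula determines $\alpha(h)$, and shows that $\alpha:\Aut(D)^\circ\to\Aut(R)$ is a continuous homomorphism.

Let $\dagger$ be the adjoint for the polarization. Since $J_z^\dagger=-J_z$, it preserves $R$ and commutes with all $\alpha(h)$. The positive involution $x\mapsto J_z^{-1}x^\dagger J_z$ preserves $R$, so $R$ is semisimple. Each derivation $d\alpha(\xi)$ is therefore $\ad r(\xi)$ for a unique $r(\xi)\in[R,R]$. By uniqueness, $r$ is a homomorphism of Lie algebras and $r(\xi)^\dagger=-r(\xi)$. Exponentiating gives \eqref{kuga}.\qed

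\subsection{Main theorem}
\begin{proof}[Proof of theorem \ref{main}]
We write $X$ for $X_\CC$. By proposition \ref{expanding}, $\Kt$ has an expanding automorphism $\varphi$ which is regular on $X$. We use the Shafarevich map and the core, both recalled in appendix \ref{appendix}.

Let $L_0\subset K$ be the function field of the target of the Shafarevich map, and let $L_1$ be the algebraic closure of $L_0$ in $\Kt$. The field $L_1$ does not change when $X$ is replaced by a finite \'etale cover. So it is stable.

The group $\Gal(\Kt/KL_1)$ is the image in $\pi_1^{et}(X)$ of the fundamental group of the geometric generic fiber. A very general closed fiber splits in the same way as the geometric generic fiber, in each of the countably many finite covers of $X$. Its fundamental group has finite image. So $\Kt$ is finite over $KL_1$, and finitely generated over $L_1$. As $\varphi$ is expanding, $\Kt=L_1$. Thus the algebraic fundamental group of $X$ is generically large.

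By lemma \ref{structure}, $X$ has a finite \'etale cover $X'$ whose core is birational to an abelian scheme over a smooth projective variety $Y$. Here $Y$ is a point or of general type. The algebraic closure of $C(Y)$ in $\Kt$ is $\Kt_Y$, because the Stein factorization of a smooth proper map has an \'etale finite part. This field is stable, since the core is compatible with finite \'etale covers. By proposition \ref{symmetric}, $Y$ is birational to a smooth quotient $S=\Gamma\backslash D$.

The map $Y\to S$ is a morphism, and it is an isomorphism outside a subset of codimension at least two in $S$. In characteristic zero an abelian scheme extends across such a subset of a smooth variety \cite[corollaire 4.5]{Gr}. So $X'$ is birational to an abelian scheme $A\to S$. It admits a polarization, as $S$ is smooth.

Since $A$ has no rational curves, the birational map is a morphism $b:X'\to A$. Its base change to $\widetilde A$ is the map $\widetilde X\to\widetilde A$. This map commutes with $\varphi$, which acts on both schemes. Let $B\subsetneq A$ be the closed set over which $b$ is not an isomorphism. Its preimage in $\widetilde A$ is $\varphi$-invariant. By proposition \ref{homogeneous}, $B$ is empty and $X'\cong A$ is a Kuga variety.

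If $X$ is of general type, then $A=S$, and the last assertion follows.
\end{proof}

\section{Varieties with $(FL)$ at many primes}\label{hodge}

We prove theorem \ref{many}. Apply theorem \ref{main} at one prime, with an isomorphism $C\cong\CC$ that respects $k$. We obtain a Kuga variety $A\to S$ covering $X_\CC$. After a further finite \'etale cover, the Zariski closure $N$ of the monodromy group $\rho(\Gamma)$ is connected.

The cover $A\to X_\CC$ is defined over $\overline\QQ$. So is $A\to S$, which is the pluricanonical map. It has a section over $\CC$, hence one over $\overline\QQ$. The hypothesis persists under finite extensions of $k$. So we may assume that the abelian scheme $A\to S$ and the map $A\to X$ are defined over $k$.

\subsection{The constant part}
Let $M$ be the generic Mumford--Tate group of $A\to S$. By \cite[theorem 1]{An}, $N$ is normal in $M^{der}$. Write
$$\Lie M^{der}=\Lie N\oplus\fm$$
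with a semisimple ideal $\fm$.

It suffices to prove that $\fm=0$. Indeed, let $D'$ be the image of $D$ in Siegel space. By \eqref{kuga} it is open in an orbit, on the compact dual, of the semisimple algebraic group with Lie algebra $r(\Lie\Aut(D))_\CC$. So the Zariski closure of $D'$ has dimension $\dim D'$. This closure is stable under $\rho(\Gamma)$, hence under $N(\CC)$. If $\fm=0$, it contains the $M^{der}(\RR)^\circ$-orbit which uniformizes the smallest special subvariety containing the image of $S$. That subvariety then has the same dimension as the image of $S$, and equals it.

Let $E=\End_\Gamma(V)$. This is a semisimple algebra containing $\fm$. By the theorem of the fixed part it carries a polarizable Hodge structure which is independent of $z\in D$. Its Hodge classes are the elements of $\End^0(A_\CC/S_\CC)$, and these commute with $\fm$.

Let $Q$ be the algebraic group of those automorphisms of the algebra $E$ which commute with $M$. Derivations of $E$ are inner, and polarizable Hodge structures are semisimple. So $\Lie Q$ consists of the derivations $\ad(e)$ with $e$ a Hodge class. Therefore
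\begin{equation}\label{fixm}
\text{every element of $Q(\QQ)$ has a positive power which fixes $\fm$ pointwise.}
\end{equation}

\subsection{Frobenius elements}
Fix a prime $\ell$. The space $E_\ell=E\otimes\QQ_\ell=H^0(S_{\overline\QQ},\End V_\ell)$ carries an action of $\Gal(\overline\QQ/k)$.

\begin{lem}\label{frobfix}
For almost all primes $v$ at which $(FL)$ holds, a positive power of $\mathrm{Frob}_v$ fixes $\fm\subset E_\ell$ pointwise. This holds for any choice of a place of $\overline\QQ$ above $v$.
\end{lem}
\begin{proof}
We may assume that $v\nmid\ell$, that $A\to S$ extends to an abelian scheme $\cA\to\cS$ with $\cS$ smooth and projective over $\cO_v$, and that $\cA\to\cX$ is finite \'etale. Choose $C\cong\CC$ so as to induce the given place of $\overline\QQ$. Take $w$, $\varphi$ and $\theta$ from lemma \ref{frobenius}, and let $g$, $\rho$ and $L=\Kt_S$ be as in section \ref{abelian}. On $C(A)$, the valuation $w$ is the Gauss valuation of $\cA$.

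The group $\Gal(\Kt/L\cdot C(A))$ is $V_\ZZ\otimes\widehat\ZZ$. It acts by translations on the division points of the generic point of $A$. Conjugation by $\varphi$ is defined on an open subgroup of it, and so induces an element $c\in GL(V_\ell)$. We compute the action of $c$ on $E_\ell$ in two ways.

By \eqref{gtau}, $c$ is the product of $\rho(g)^{-1}$ and an element of the $\ell$-adic closure of $\rho(\Gamma)$. The second factor centralizes $E_\ell$. The first normalizes $N$, since $g$ commensurates the deck group. So it normalizes $E$. It also preserves the Hodge structure of $E$, because it conjugates each $J_z$ to some $J_{z'}$. Hence $c$ acts on $E_\ell$ through an element of $Q(\QQ)$.

For the second computation, note that the covers $[\ell^i]:A_L\to A_L$ remain connected and \'etale over the residue field of $L$. So the decomposition group of $w$ in $V_\ZZ\otimes\widehat\ZZ$ surjects onto $V_\ZZ\otimes\ZZ_\ell$. Being a closed subgroup, it contains this factor. The factor acts faithfully on $\kappa$, by translations on the $\ell$-power division points of the generic point of the special fiber of $\cA$.

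Choose $n\geq1$ such that $\theta^n$ fixes the function field of $\cA_{\FF_v}$. The $q$-th power map commutes with all automorphisms of $\kappa$. So conjugation by $\phibar^n$ agrees with conjugation by $\theta^n$. The latter takes the translation by a torsion point $t$ to the translation by $\theta^n(t)$. Thus $c^n$ is the Galois action of $\theta^n$ on the Tate module of the generic fiber of $\cA_{\FF_v}\to\cS_{\FF_v}$.

By smooth proper base change, $E_\ell=H^0(\cS_\FF,\End V_\ell)$. On this space $\theta^n$ acts through its restriction to $\FF$. That restriction is $a\mapsto a^{1/q^n}$, a nonzero power of $\mathrm{Frob}_v$. So a nonzero power of $\mathrm{Frob}_v$ acts through $Q(\QQ)$, and we conclude by \eqref{fixm}.
\end{proof}

The exponent in the lemma can be taken independent of $v$. Indeed, $\mathrm{Frob}_v$ has finite order on the span of the translates of $\fm$ by its powers, and elements of finite order in $GL_j(\QQ_\ell)$, $j\leq\dim E$, have bounded order. By Chebotarev's theorem there is then an $e\geq1$ such that $\gamma^e$ fixes $\fm$ for every $\gamma\in\Gal(\overline\QQ/k)$.

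In a compact $\ell$-adic Lie group, the $e$-th powers contain a neighborhood of the identity. So an open subgroup of the Galois group fixes $\fm$. Faltings' theorem over finitely generated fields \cite[chapter VI]{FW} now gives
$$\fm\subset\End^0(A_\CC/S_\CC)\otimes\QQ_\ell.$$
The right side commutes with $\fm$. So $\fm$ is both abelian and semisimple, hence zero. This proves theorem \ref{many}.\qed

\section{Examples of varieties with $(FL)$}\label{examples}

The following remarks are not used in the proofs.

\begin{rem}
The standard examples come from a compact Shimura subvariety of Siegel space, of neat level. At almost all primes that split in the reflex field its ordinary locus is dense \cite{Bu2}. By Noot's linearity theorem \cite{No}, that locus is preserved by the canonical lift of Frobenius, which is a branch of a Hecke correspondence. This gives $(FL)$ for the connected components, and, through the universal $p$-isogeny, for the universal abelian schemes over them. We make no claim here about $(FL)$ for quotients which are not of abelian type.
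\end{rem}

\begin{rem}
One prime does not suffice for the conclusion of theorem \ref{many}. Let $X$ be an elliptic curve without complex multiplication which has supersingular reduction. A power of Frobenius is multiplication by an integer, so $(FL)$ holds. The curve is a Kuga variety over a point, but it is not of Hodge type.
\end{rem}

\begin{rem}
Both parts of $(FL)$ are needed. The map $x\mapsto x^q$ lifts the Frobenius of $\mathbb P^1$, but is ramified. On the other hand, there are \'etale correspondences with Zariski dense orbits on some K3 surfaces, and on some abelian surfaces blown up at the origin, namely graphs of automorphisms. Neither kind of surface is covered by a Kuga variety.
\end{rem}

\begin{rem}
By theorem \ref{main}, a variety with $(FL)$ is aspherical and has no rational curves. A surface with $(FL)$ has a finite \'etale cover which is an abelian surface, the product of an elliptic curve and an arithmetic curve, or an arithmetic quotient of the ball or the bidisc.
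\end{rem}

\appendix
\section{The Shafarevich map and the core}\label{appendix}

Here $X$ is a connected smooth projective complex variety, and $\Pi=\pi_1^{et}(X)$. We use the following results.
\begin{itemize}
\item[(I)] (Koll\'ar \cite[\S4]{Ko}.) There is an almost holomorphic map from $X$ with connected fibers, the algebraic \emph{Shafarevich map}. It contracts a subvariety $Z$ through a very general point if and only if the fundamental group of the normalization of $Z$ has finite image in $\Pi$. For a finite \'etale cover it is given by Stein factorization. One calls $\Pi$ \emph{generically large} if this map is birational.
\item[(II)] (Campana \cite[\S3, \S5]{Ca}.) There is an almost holomorphic map from $X$ with connected fibers, the \emph{core}, whose very general fibers are special. It is constant or a fibration of general type. The latter means that the orbifold base of every holomorphic model is of general type. For a finite \'etale cover the core is given by Stein factorization. The Albanese map of a special manifold is surjective with connected fibers.
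\item[(III)] (OpenAI \cite[theorem 1.1]{OA}.) The fundamental group of a special compact K\"ahler manifold is virtually abelian. In dimension at most three this is proved in \cite{CC}. For the image under a complex linear representation it is \cite[theorem 7.8]{Ca}.
\item[(IV)] (Koll\'ar \cite[theorem 6.3]{Ko}.) Suppose that $\Pi$ is generically large, and that $X$ has a rational fibration whose very general fiber is birational to an abelian variety. Then on some finite \'etale cover of $X$ the induced fibration is birational to an abelian scheme over a smooth projective base.
\end{itemize}

The next lemma is a direct combination of these results.

\begin{lem}\label{structure}
If $\Pi$ is generically large, then $X$ has a finite \'etale cover whose core is birational to an abelian scheme over a smooth projective variety $Y$, with $Y$ a point or of general type.
\end{lem}
\begin{proof}
Let $F$ be a very general fiber of the core. By (III), the closure of the image of $\pi_1(F)$ in $\Pi$ has an open abelian subgroup. This is the only use of (III). If $X$ is of general type then $F$ is a point, and (III) is not needed. After passing to a finite \'etale cover of $X$ we may assume that the image is abelian. Then $\pi_1(F)\to\Pi$ factors through $H_1(F,\ZZ)$.

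The fundamental group of a general fiber of the Albanese map of $F$ has finite image in $H_1(F,\ZZ)$, hence in $\Pi$. As $\Pi$ is generically large, the Albanese map is generically finite. By (II) it is birational.

Now (IV) gives the abelian scheme. It is a smooth model of the core, so it has no multiple fibers and its orbifold base is $Y$ itself. By (II), $Y$ is a point or of general type.
\end{proof}

\end{document}
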